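\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\rr{\mathbb{R}}\def\cc{\mathbb{C}}\def\ee{\mathbb{E}}\def\pp{\mathbb{P}}
\def\d{\mathrm{d}}\def\e{\mathrm{e}}\def\eps{\varepsilon}
\def\mfa{\mathfrak{a}}\def\mfb{\mathfrak{b}}\def\bz{\boldsymbol{z}}
\def\cS{\mathcal{S}}\def\cA{\mathcal{A}}\def\cH{\mathcal{H}}
\def\cG{\mathcal{G}}\def\cO{\mathcal{O}}\def\cN{\mathcal{N}}
\def\Im{\operatorname{Im}}\def\tr{\operatorname{tr}}

\title{A tridiagonal model with external source\\
and the multi-spiked stochastic Airy operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a tridiagonal model for the Gaussian $\beta$-ensemble with an arbitrary
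external source, for every $\beta>0$. When the source has rank $K$, the entries
are driven by a Markov chain in dimension $2K$. In the critical BBP regime the
model scales to a scalar random Schr\"odinger operator: the stochastic Airy
operator plus an independent potential built from an explicit diffusion. The
multi-spiked edge is therefore a Sturm--Liouville spectrum for every $\beta$ and
every finite rank. As an application, edge processes with different numbers of
critical spikes are mutually singular.
\end{abstract}

\section{Introduction}

Take $G$ to be a GOE, GUE or GSE matrix ($\beta=1,2,4$) of size $n$, with
off-diagonal entries of unit variance, and let
$A=\operatorname{diag}(a_1,\dots,a_n)$ be deterministic. The law of the
eigenvalues of $G+A$ has a natural extension to all $\beta>0$, recalled below.
Our main example is
\begin{equation}\label{eq:crit}
n=N+K,\qquad a_1=\dots=a_N=0,\qquad a_{N+i}=N^{1/2}+\alpha_iN^{1/6},
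\end{equation}
with $K$ and $\alpha_1,\dots,\alpha_K\in\rr$ fixed. This is the critical window
of the Baik--Ben Arous--P\'ech\'e (BBP) transition \cite{BBP,Peche}.

For $A=0$, much of the general $\beta$ theory rests on the tridiagonal model of
Dumitriu and Edelman \cite{DE} and on its edge limit, the stochastic Airy
operator \cite{RRV}. Bloemendal and Vir\'ag \cite{BV1} showed that one spike
changes one entry of the matrix and the boundary condition of the operator. For
$K$ spikes they used a band matrix, whose limit has a $K\times K$ matrix-valued
potential \cite{BV2}. Both objects contain real, complex or quaternion
Gaussians, and are defined only for $\beta=1,2,4$. They pointed out this
obstruction and asked for multi-spiked models at general $\beta$ that extend
their rank one models. Recently, Landon and Stojimirovic \cite{LS} constructed
the limit of the largest eigenvalues in the regime \eqref{eq:crit} for all
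$\beta>0$. Their description takes the zeros of a renormalized infinite series
$K$ times in succession, and does not involve an operator.

In this paper we find the tridiagonal model and the operator, for all $\beta>0$.
No band structure is needed, whatever the rank of $A$.

We first describe the operator for a single spike $\alpha$. Let $B$ and $Z$ be
independent standard Brownian motions, and solve
\[
\d w=q\,\d x,\qquad \d q=\tfrac{2}{\sqrt\beta}\sqrt q\,\d Z+(1-2wq)\,\d x,
\qquad w(0)=-\alpha,\quad q(0)=0.
\]
Our result says that the spiked edge is the \emph{Dirichlet} spectrum of
$-\partial_x^2+x+\frac{2}{\sqrt\beta}B'-2q$ on the half-line. The spike has moved
from the boundary condition into the potential. When $\beta=\infty$ we have
$w'+w^2=x+\alpha^2$, and this is the classical Darboux transformation of the Airy
operator. A scalar boundary condition has room for only one spike, but a
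potential has room for any number. For $K$ spikes the operator is
\begin{equation}\label{eq:H}
\cH=-\frac{\d^2}{\d x^2}+x+\frac{2}{\sqrt\beta}B'(x)-2\sum_{i=1}^Kq_i(x),
\end{equation}
where $w_i(0)=-\alpha_i$, $q_i(0)=0$ and
\begin{equation}\label{eq:sde}
\d w_i=q_i\,\d x,\qquad
\d q_i=\frac{2}{\sqrt\beta}\sqrt{q_i}\,\d Z_i
+\Big(1-2w_iq_i+\sum_{j\ne i}\frac{2q_iq_j}{w_i-w_j}\Big)\d x,
\end{equation}
with $B,Z_1,\dots,Z_K$ independent.

The matrix model comes from running the Lanczos algorithm on $G+A$ from a random
vector, while keeping track of what is left of $A$. Take $\beta\in\{1,2,4\}$. At
each step, the column to be reduced is a Gaussian vector plus a vector
contributed by $A$. In an eigenbasis of the remaining block of $A$, the squared
moduli of its coordinates are independent noncentral $\chi^2_\beta$ variables.
Rotating this column onto the next basis vector preserves the law of the
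remaining block of $G$. Its effect on the remaining block of $A$ depends, up to a
change of basis, only on those squared moduli. We get a recursion in which
$\beta$ is just a parameter. For other values of $\beta$ there is no rotation
group, and the point of our first theorem is that the recursion still produces
the right law.

\subsection{Statement of main results}

\subsubsection{Definition of processes}\label{sec:def}

Fix $\beta>0$ and put $\sigma=2/\beta$. For $y\ge0$ let $\cG(y)$ be the law on
$(0,\infty)$ with Laplace transform
\begin{equation}\label{eq:laplace}
s\mapsto(1+\sigma s)^{-1/\sigma}\exp\Big(-\frac{ys}{1+\sigma s}\Big).
\end{equation}
This is $\beta^{-1}$ times a noncentral $\chi^2_\beta$ variable with
noncentrality $\beta y$. In particular $\cG(0)$ is the Gamma law with shape
$\beta/2$ and mean $1$. The letter $g$, with or without an index, denotes a fresh
centered Gaussian of variance $\sigma$.

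\paragraph{The ensemble and its edge.}
For $a\in\rr^n$ define a law $\nu_a$ on $n$-point configurations by induction,
starting from the empty configuration. Given
$\lambda\sim\nu_{(a_1,\dots,a_{n-1})}$ and independent $z_j\sim\cG(0)$, let
$\nu_a$ be the law of the $n$ solutions $u$ of
\begin{equation}\label{eq:secular}
u-a_n-g-\sum_{j=1}^{n-1}\frac{z_j}{u-\lambda_j}=0 .
\end{equation}
They are almost surely distinct. This is the Gaussian $\beta$-ensemble with
external source $a$. It is also the time one law of Dyson Brownian motion started
from $a$, and for $\beta=1,2,4$ it is the law of the spectrum of $G+A$
\cite{For,PX}.

For an increasing sequence $\mfa$ and positive weights $\bz$, set
\[
F(E;\mfa,\bz)=\lim_{r\to\infty}\Big(\sum_{j=1}^r\frac{z_j}{E-\mfa_j}
+\frac2\pi\Big(\frac{3\pi r}{2}\Big)^{1/3}\Big).
\]
Let $\mfa^{(0)}$ be the Airy$_\beta$ point process, oriented so that it is
bounded below. Let $\bz^{(1)},\bz^{(2)},\dots$ be independent sequences of
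i.i.d.\ $\cG(0)$ variables, independent of $\mfa^{(0)}$. Following \cite{LS}, let
$\mfa^{(i)}$ be the increasing sequence of solutions of
$F(E;\mfa^{(i-1)},\bz^{(i)})=\alpha_i$. Then $\mfa^{(K)}$ is the edge limit of
$\nu_a$ in the regime \eqref{eq:crit}; see Theorem \ref{thm:LS}.

\paragraph{The tridiagonal model.}
A \emph{marked spectrum} of size $n$, with points $\lambda_i\in\rr$ and weights
$z_i\ge0$, is the pair of polynomials $(P,Q)$ given by
\[
P(u)=\prod_{i=1}^n(u-\lambda_i),\qquad
\frac{Q(u)}{P(u)}=\sum_{i=1}^n\frac{z_i}{u-\lambda_i}.
\]
Their coefficients form a closed set $\cS_n\subset\rr^{2n}$. We use two
operations.
\begin{itemize}
\item \emph{Heating} replaces each weight $y$ by an independent sample from
$\cG(y)$. By \eqref{eq:laplace}, it does not matter how weight is shared among
equal points.
\item \emph{Stripping} applies when $b^2:=\sum z_i>0$. It returns $b>0$, a number
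$c$ and a pair $(P^-,Q^-)$, defined by Euclidean division:
\begin{equation}\label{eq:strip}
P^-=Q/b^2,\qquad P=(u-c)P^--Q^-,\qquad \deg Q^-<n-1 .
\end{equation}
\end{itemize}
To interpret stripping, write $\operatorname{diag}(\lambda)$ in an orthonormal
basis with first vector $(\sqrt{z_i}/b)_i$, chosen so that the lower right block
is diagonal. By the Schur complement formula, $c=\sum\lambda_iz_i/b^2$ is the
corner entry and $(P^-,Q^-)\in\cS_{n-1}$. Its points are the other diagonal
entries, and its weights are the squares of the other entries of the first
column.

Now start with points $a_1,\dots,a_n$ and zero weights. For $k=1,\dots,n$, heat
and then strip, and call the resulting numbers $b_k$ and $c_k$. Define
\begin{equation}\label{eq:J}
J_a=\begin{pmatrix}
c_1+g_1&b_2&&\\
b_2&c_2+g_2&\ddots&\\
&\ddots&\ddots&b_n\\
&&b_n&c_n+g_n
\end{pmatrix}.
\end{equation}
For $a=0$ we have $c_k=0$ and $\beta b_k^2\sim\chi^2_{\beta(n-k+1)}$, so $J_0$ is
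the Dumitriu--Edelman matrix.

\paragraph{The operator.}
The singularity of \eqref{eq:sde} at $w_i=w_j$ disappears if we encode the points
$w_i$ and weights $q_i$ as $X=(P,Q)\in\cS_K$. Let $S=\sum q_i$, which is the
coefficient of $u^{K-1}$ in $Q$, and let $R=uQ-SP$. By a \emph{solution} of
\eqref{eq:sde} we mean a continuous adapted $\cS_K$-valued process with
$X(0)=(\prod_i(u+\alpha_i),0)$ and
\begin{equation}\label{eq:mp}
\begin{gathered}
\d P=-Q\,\d x,\qquad \d Q=(\partial_uP-2R)\,\d x+\d\cN,\\
\d\langle\cN(u),\cN(v)\rangle=2\sigma\,\frac{P(u)Q(v)-Q(u)P(v)}{u-v}\,\d x,
\end{gathered}
\end{equation}
where $\cN$ is a polynomial-valued local martingale. While the $w_i$ are
distinct, this is \eqref{eq:sde} by It\^o's formula. For $K=0$ we put $S=0$.

Take $B$ independent of $X$ and set
\begin{equation}\label{eq:Omega}
\Omega(x)=\frac{x^2}{2}+\frac{2}{\sqrt\beta}B(x)-2\int_0^xS(t)\,\d t .
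\end{equation}
The meaning of \eqref{eq:H} is $\cH f=-(f'-\Omega f)'-\Omega f'$. The next result
is proved in Sections \ref{sec:limit} and \ref{sec:approx}.

\begin{prop}\label{prop:wd}
For all $\beta>0$ and $\alpha\in\rr^K$, the system \eqref{eq:mp} has a solution,
and it is unique in law. Almost surely $S(x)=O(\sqrt x)$ and
$\int_0^xS=(K+o(1))\sqrt x$ as $x\to\infty$, and $\cH$ is in the limit point case
at infinity.
\end{prop}

Hence $\cH$ has a Weyl function $m(E)=\psi'(0)/\psi(0)$, where $\psi$ is the
square integrable solution of $\cH\psi=E\psi$ for $E\notin\rr$.

\subsubsection{Statement of main results}

\begin{thm}\label{thm:matrix}
Let $\beta>0$, $n\ge1$ and $a\in\rr^n$. The eigenvalues
$\lambda_1>\dots>\lambda_n$ of $J_a$ have law $\nu_a$. Moreover,
\[
b_1^2\,(u-J_a)^{-1}_{11}=\sum_{j=1}^n\frac{z_j}{u-\lambda_j},
\]
where the $z_j$ are i.i.d.\ with law $\cG(0)$ and independent of the eigenvalues.
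\end{thm}

\begin{thm}\label{thm:main}
Let $\beta>0$, $K\ge0$ and $\alpha_1,\dots,\alpha_K\in\rr$. The Weyl function $m$
of \eqref{eq:H} is almost surely meromorphic, and has the same law as
$-F(\,\cdot\,;\mfa^{(K)},\bz^{(K+1)})$. In particular, the spectra of $\cH$ with
the boundary conditions
\[
f(0)=0\qquad\text{and}\qquad f'(0)=-\alpha_{K+1}f(0)
\]
have the joint law of $\mfa^{(K)}$ and $\mfa^{(K+1)}$. This holds jointly over
all $\alpha_{K+1}\in\rr$.
\end{thm}

For $\beta=1,2,4$ it follows that the matrix-valued operator of \cite{BV2}, with
boundary matrix $-\operatorname{diag}(\alpha_1,\dots,\alpha_K)$, has the same
spectrum in law as the scalar Dirichlet operator \eqref{eq:H}.

Each spike leaves a term of average size $-x^{-1/2}$ in the potential. This is
just large enough to be detected through the white noise, so the critical spikes
can be counted from one sample of the edge.

\begin{cor}\label{cor:sing}
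Fix $\beta>0$ and $K\ne K'$. For any two choices of the spike parameters, the
laws of $\mfa^{(K)}$ and $\mfa^{(K')}$ are mutually singular.
\end{cor}

Theorem \ref{thm:matrix} also yields a formula for spherical integrals and a
bidiagonal model for the $\beta$-Wishart ensemble with arbitrary covariance.
These are in Appendix \ref{app:wishart}.

We comment on the proofs. Theorem \ref{thm:matrix} is proved in Section
\ref{sec:exact}. We use two differential operators on marked spectra. One, $Y_n$,
generates heating. The other, $D_n$, generates Dyson Brownian motion together
with the motion of the spectral weights. They commute, and stripping turns $D_n$
into $\frac\sigma2\partial_c^2+Y_{n-1}+D_{n-1}$. These two identities replace
rotational invariance. They factor $\e^{Y_n+D_n}$ into $n$ explicit steps, one
for each row of $J_a$.

Theorem \ref{thm:main} is proved in Section \ref{sec:main}. In the regime
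\eqref{eq:crit} only $K$ points of the marked spectrum move, and they scale to
\eqref{eq:sde}. Since we work with Weyl functions, we only need the first
$O(N^{1/3})$ rows of $J_a$. We note that the operator carries two consecutive
levels of the system of \cite{LS}. We do not represent three or more levels
jointly by one operator.

\subsection{Relation to other work}

Tridiagonalization of Gaussian matrices goes back to Trotter \cite{Tro}, and the
extension to all $\beta$ to \cite{DE}. For a general source, the known
construction is the recursion \eqref{eq:secular}, given by Forrester \cite{For}
and studied as a corners process by Petrov and Xu \cite{PX}. There is a similar
recursion in the Wishart case \cite{DEKV}. These constructions recompute the
whole spectrum at each step, even for a source of rank two.

Any random spectrum becomes a Jacobi matrix once it is given weights. What is
needed for an operator limit is a usable description of the entries, and this is
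what Theorem \ref{thm:matrix} supplies. Holcomb and Paquette \cite{HP} derive
stochastic equations for Jacobi matrices whose eigenvalues follow Dyson Brownian
motion, and Edelman, Jeong and Nissim \cite{EJN} study the tridiagonalized GOE
process. Their limit theorems concern corners of bounded size.

The closest works are \cite{BV1,BV2} and \cite{LS}. We use the main theorem of
\cite{LS} to identify the spectrum of $\cH$. When $K=0$ the statement about
spectra in Theorem \ref{thm:main} recovers \cite{RRV,BV1}, and $F$ is the
Airy--Green function of Bykhovskaya, Gorin and Sodin \cite{BGS}; see also
\cite{BWZ}. As far as we know, the operator \eqref{eq:H} is new for every
$K\ge1$, including at classical $\beta$.

Several ingredients are borrowed. For classical $\beta$, the operator $D_n$ comes
from the Dyson eigenvector flow; see \cite{BY}. Passing from generators to
semigroups through symmetric polynomials is the method of Ramanan and Shkolnikov
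\cite{RS}. Uniqueness by moments is standard for polynomial diffusions \cite{FL}.
The interaction term in \eqref{eq:sde} is that of Calogero's goldfish system
\cite{Cal}, which is linearized by passing to the coefficients of $P$.

\section{Preliminaries}

We collect the results that we quote. The first is
\cite[Proposition 1.1 and Theorem 1.2]{LS}.

\begin{thm}\label{thm:LS}
The sequences $\mfa^{(i)}$ are almost surely well defined, tend to infinity, and
satisfy $\mfa^{(i+1)}_1<\mfa^{(i)}_1<\mfa^{(i+1)}_2<\cdots$. In the regime
\eqref{eq:crit}, let $\lambda^{(i)}_1>\lambda^{(i)}_2>\cdots$ be the
configuration of size $N+i$ produced by \eqref{eq:secular}. Then the variables
$N^{1/6}(2\sqrt N-\lambda^{(i)}_j)$, for $0\le i\le K$ and $j\ge1$, converge to
the $\mfa^{(i)}_j$ in finite dimensional distributions.
\end{thm}

The second is the form bound of \cite[Section 2]{RRV}.

\begin{lem}\label{lem:RRV}
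Almost surely there are $c>0$ and $C<\infty$ such that, for all real compactly
supported $f\in H^1[0,\infty)$ with $f(0)=0$,
\[
\int\Big(f'^2+xf^2-\frac{4}{\sqrt\beta}Bff'\Big)\ge c\int(f'^2+xf^2)-C\int f^2 .
\]
\end{lem}

The third is Weyl theory for distributional potentials. Let $\Omega$ be any real
continuous function on $[0,\infty)$ with $\Omega(0)=0$. With
$\psi^{[1]}=\psi'-\Omega\psi$, the equation $\cH\psi=E\psi$ reads
\begin{equation}\label{eq:ode}
\frac{\d}{\d x}\begin{pmatrix}\psi^{[1]}\\ \psi\end{pmatrix}
=\begin{pmatrix}-\Omega&-E-\Omega^2\\ 1&\Omega\end{pmatrix}
\begin{pmatrix}\psi^{[1]}\\ \psi\end{pmatrix}.
\end{equation}
We are in the \emph{limit point case} if, for some $E\in\cc$, some solution is
not in $L^2$. Parts (i) and (ii) below are in \cite{EGNT1}, and (iii) is the
Borg--Marchenko theorem in the form proved in \cite{EGNT2}.

\begin{prop}\label{prop:weyl}
In the limit point case the following hold.
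\begin{enumerate}
\item[(i)] For $E\notin\rr$ there is a nonzero $L^2$ solution $\psi$, unique up
to a scalar. The function $m(E)=\psi'(0)/\psi(0)$ is analytic and maps the upper
half-plane to itself.
\item[(ii)] The conditions $f(0)=0$ and $f'(0)=-\alpha f(0)$ define self-adjoint
operators. If $m$ is meromorphic on $\cc$, their spectra are the poles of $m$ and
the solutions of $m=-\alpha$, respectively.
\item[(iii)] The function $m$ determines $\Omega$.
\end{enumerate}
\end{prop}

We will identify laws on $\cS_n$ by their moments. Let $\cA_n$ be the algebra of
polynomials in the coefficients of $P$ and $Q$. Expanding $P'/P$ and $Q/P$ at
infinity shows that it is generated by
\[
p_k=\sum_i\lambda_i^k,\qquad \mu_k=\sum_iz_i\lambda_i^k,\qquad k\ge0 .
\]
For $X\in\cS_n$ put $|X|=\max_i|\lambda_i|+(\sum_iz_i)^{1/2}$.

\begin{lem}\label{lem:moments}
Among random vectors $(X_1,\dots,X_r)\in\cS_n^r$ for which each $|X_j|$ has a
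finite exponential moment, the law is determined by the numbers
$\ee\prod_jf_j(X_j)$ with $f_j\in\cA_n$.
\end{lem}

\begin{proof}
Represent each $X_j$ by the pair
$(H,v)=(O\operatorname{diag}(\lambda)O^T,O\sqrt z)$, using independent Haar
orthogonal matrices $O$. By the first fundamental theorem of invariant theory
\cite{Weyl}, the average over $O$ of a polynomial in $(H,v)$ is a polynomial in
$\tr H^k=p_k$ and $v^TH^kv=\mu_k$. So the joint moments of the entries of these
pairs are determined. The entries have exponential moments, so their joint law is
determined. Finally, $(H,v)$ determines $X_j$.
\end{proof}

\subsection{Notation}

We write $P_i=P/(u-\lambda_i)$, so that $Q=\sum z_iP_i$ and $P'=\sum P_i$. For a
second order operator $L$ with $L1=0$, put $\Gamma_L(f,h)=L(fh)-fLh-hLf$. Then
\begin{equation}\label{eq:chain}
L\varphi(f_1,\dots,f_r)=\sum_i\partial_i\varphi\,Lf_i
+\frac12\sum_{i,j}\partial_i\partial_j\varphi\,\Gamma_L(f_i,f_j).
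\end{equation}
The law $\cG(y)$ is the time one law of the diffusion with generator
$\sigma z\partial_z^2+\partial_z$ started from $y$, which is $\beta^{-1}$ times a
squared Bessel process. Heating is therefore generated by
\[
Y_n=\sum_{i=1}^n\big(\sigma z_i\partial_{z_i}^2+\partial_{z_i}\big).
\]
This operator satisfies $Y_nQ=P'$ and
\begin{equation}\label{eq:bez}
\Gamma_{Y_n}(Q(u),Q(v))=2\sigma\sum_iz_iP_i(u)P_i(v)
=2\sigma\,\frac{P(u)Q(v)-Q(u)P(v)}{u-v}.
\end{equation}
In particular $Y_n$ preserves $\cA_n$.

\section{Limiting process}\label{sec:limit}

Here we prove Proposition \ref{prop:wd}, apart from the existence of a solution,
which comes from Section \ref{sec:approx}. Points and weights are now called
$w_i$ and $q_i$, so $S=\mu_0$ and $R=\sum w_iq_iP_i$.

Let $T$ be the derivation of $\cA_K$ with $TP=-Q$ and $TQ=0$. By \eqref{eq:bez},
the system \eqref{eq:mp} says that
$\cN^f=f(X)-f(X(0))-\int Lf(X)\,\d x$ is a local martingale for all $f\in\cA_K$,
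where
\[
L=L_0-2\sum_iw_iq_i\partial_{q_i},\qquad L_0=T+Y_K .
\]
Writing $\Gamma=\Gamma_{Y_K}$, we have
$\d\langle\cN^f,\cN^h\rangle=\Gamma(f,h)\,\d x$. Expanding the identities
$T(P'/P)=-(Q/P)'$ and $T(Q/P)=(Q/P)^2$ at infinity gives
\begin{equation}\label{eq:Lmom}
Lp_k=k\mu_{k-1},\qquad L\mu_k=\sum_{i+j=k-1}\mu_i\mu_j+p_k-2\mu_{k+1}.
\end{equation}

\subsection{Uniqueness}

\begin{lem}\label{lem:mono}
Along a continuous path in $\cS_K$ with $\d P=-Q\,\d x$, we have
$p_1(x)=p_1(0)+\int_0^xS$ and $\min_iw_i(x)\ge\min_iw_i(0)$. Moreover,
$\sum_i\max(w_i,0)^2$ is nondecreasing.
\end{lem}

\begin{proof}
Since $\d p_k=k\mu_{k-1}\,\d x$, we have
$\d\sum\varphi(w_i)=\sum q_i\varphi'(w_i)\,\d x$ for polynomials $\varphi$. The
integrated form extends to $\varphi\in C^1$ by approximation. With
$w_*=\min_iw_i(0)$, take $\varphi(w)$ equal to $w$, to $\min(w-w_*,0)^2$ and to
$\max(w,0)^2$.
\end{proof}

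In particular, for each $\ell>0$ there is a deterministic $C_\ell$ with
\begin{equation}\label{eq:apriori}
\sup_{x\le\ell}|X(x)|\le C_\ell\Big(1+\sup_{x\le\ell}S(x)\Big).
\end{equation}

\begin{lem}\label{lem:unique}
All solutions of \eqref{eq:mp}, in any filtration, have the same law.
\end{lem}

\begin{proof}
First replace $L$ by $L_0$. Since $L_0S=K$ and $\Gamma(S,S)=2\sigma S$, the
process $\beta S$ is then a squared Bessel process of dimension $\beta K$. By
\eqref{eq:apriori}, $\sup_{x\le\ell}|X(x)|$ has an exponential moment, and all
the local martingales are martingales. In the coefficients of $(P,Q)$, the drift
of $L_0$ is affine and its covariance \eqref{eq:bez} has degree at most two. So
$L_0$ preserves the finite dimensional space of polynomials of degree at most
$k$, for each $k$. Solving the resulting linear equation gives
\[
\ee[f(X(x+t))\mid\mathcal F_x]=(\e^{tL_0}f)(X(x)),\qquad f\in\cA_K .
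\]
By Lemma \ref{lem:moments}, this determines the law of $X$.

Now let $X$ solve the problem for $L$ under $\pp$. With $h=-\mu_1/\sigma$ we have
$L=L_0+\Gamma(h,\cdot)$. Let
$\mathcal E=\exp(-\cN^h-\frac12\langle\cN^h\rangle)$, a positive functional of
the path of $X$. Let $\tau_r$ be the first time $S$ reaches $r$. By
\eqref{eq:apriori} and Novikov's criterion,
$\pp_r=\mathcal E(\ell\wedge\tau_r)\,\pp$ is a probability measure. By Girsanov's
theorem, under $\pp_r$ the process solves the problem for $L_0$ up to time
$\ell\wedge\tau_r$. Optional stopping for $S$ gives
$\pp_r[\tau_r\le\ell]\le K\ell/r$. Therefore
\[
\ee\,\mathcal E(\ell)\ge\pp_r[\tau_r>\ell]\longrightarrow1\qquad(r\to\infty).
\]
So $\mathcal E(\ell)\,\pp$ is a probability measure, and under it $X$ solves the
problem for $L_0$ on $[0,\ell]$. That law is unique. Dividing by
$\mathcal E(\ell)$ recovers the law of $X$ under $\pp$.
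\end{proof}

\subsection{Growth of the potential}

In this subsection constants may be random.

\begin{lem}\label{lem:growth}
For a solution of \eqref{eq:mp}, almost surely $S(x)=O(\sqrt x)$ and
$\int_0^xS=(K+o(1))\sqrt x$.
\end{lem}

\begin{proof}
A continuous local martingale $\cN$ started at zero is a time changed Brownian
motion, so $|\cN|\le C(1+\langle\cN\rangle^{2/3})$. Put $\Lambda=p_2+S$. By
\eqref{eq:Lmom},
\begin{equation}\label{eq:Lambda}
L\Lambda=K,\qquad\Gamma(\Lambda,\Lambda)=2\sigma S .
\end{equation}
Lemma \ref{lem:mono} gives $\int_0^xS\le C(1+\sqrt{\Lambda(x)})$. Hence
$|\Lambda(x)-Kx|\le C(1+\sqrt{\Lambda(x)})$, and so
\[
\Lambda(x)=Kx+O(\sqrt x),\qquad\int_0^xS=O(\sqrt x).
\]
By Lemma \ref{lem:mono} again, $p_2$ differs from a nondecreasing function by a
bounded amount. Thus $S(x)\le S(t)+O(\sqrt x)$ for $t\in[x-1,x]$. Integrating
over $t$ gives $S(x)=O(\sqrt x)$, and then $p_2(x)=Kx+O(\sqrt x)$.

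Next put $\Lambda_2=p_4+2\mu_2+S^2$. By \eqref{eq:Lmom},
\[
L\Lambda_2=2p_2+2(K+\sigma)S,\qquad
\Gamma(\Lambda_2,\Lambda_2)=8\sigma\sum_iq_i(w_i^2+S)^2\le8\sigma S\Lambda^2 .
\]
The quadratic variation of $\Lambda_2$ is $O(x^{5/2})$, so
$\Lambda_2=Kx^2+o(x^2)$. Since $\mu_2\le p_2S=O(x^{3/2})$, we get
$p_4=Kx^2+o(x^2)$. It follows that
\[
\sum_i(w_i^2-x)^2=p_4-2xp_2+Kx^2=o(x^2).
\]
The $w_i$ are bounded below, so $w_i/\sqrt x\to1$ for every $i$. We conclude
using $\int_0^xS=p_1(x)-p_1(0)$.
\end{proof}

\begin{lem}\label{lem:lp}
Almost surely, $\cH$ is in the limit point case.
\end{lem}

\begin{proof}
We use the classical argument for semibounded operators. Let
$\mathfrak h(f)=\int(f'^2-2\Omega ff')$. By Lemmas \ref{lem:RRV} and
\ref{lem:growth}, $\mathfrak h(f)\ge-C\|f\|_2^2$ for compactly supported $f$ with
$f(0)=0$. Let $\psi$ solve \eqref{eq:ode} with $E=-C-1$, $\psi(0)=0$ and
$\psi'(0)=1$. For a smooth cutoff $\chi$, integration by parts gives
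$\mathfrak h(\chi\psi)=E\|\chi\psi\|_2^2+\|\chi'\psi\|_2^2$. Hence
$\|\chi\psi\|_2\le\|\chi'\psi\|_2$. If $\psi$ were in $L^2$, then letting
$\chi\uparrow1$ with $\|\chi'\|_\infty\to0$ would give $\psi=0$, which is false.
\end{proof}

\section{Pre-limiting process}

\subsection{Proof of Theorem \ref{thm:matrix}}\label{sec:exact}

Where the points $\lambda_i$ are distinct, define
\begin{gather*}
D_n=\frac\sigma2\sum_i\partial_{\lambda_i}^2
+\sum_{i\ne j}\frac{\partial_{\lambda_i}}{\lambda_i-\lambda_j}
+\sum_{i<j}\frac{W_{ij}}{(\lambda_i-\lambda_j)^2},\\
W_{ij}=\sigma z_iz_j(\partial_{z_i}-\partial_{z_j})^2
+(z_j-z_i)(\partial_{z_i}-\partial_{z_j}).
\end{gather*}
We only let $D_n$ act on polynomials, so collisions play no role, even for
$\beta<1$.

\begin{lem}\label{lem:commute}
The operator $D_n$ preserves $\cA_n$ and commutes with $Y_n$.
\end{lem}

\begin{proof}
Let $\phi_i(u)=(u-\lambda_i)^{-1}$, and put $U=\sum\phi_i=P'/P$ and
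$M=\sum z_i\phi_i=Q/P$. Put also
\[
h(u,v)=\sum_iz_i\phi_i(u)\phi_i(v)=-\frac{M(u)-M(v)}{u-v}.
\]
Since $\phi_i-\phi_j=(\lambda_i-\lambda_j)\phi_i\phi_j$, we have
\[
D_nM=\sigma\sum_iz_i\phi_i^3
+\sum_{i<j}\frac{(z_i\phi_i+z_j\phi_j)(\phi_i-\phi_j)}{\lambda_i-\lambda_j}
=\sigma\sum_iz_i\phi_i^3+\sum_{i\ne j}z_i\phi_i^2\phi_j .
\]
In $\Gamma_{D_n}(M(u),M(v))$, the derivatives in $\lambda$ give the diagonal
terms of $\sigma h^2$ and the $W_{ij}$ give the off-diagonal terms. Thus
\begin{equation}\label{eq:DM}
D_nM=\frac{\sigma-1}{2}M''-UM',\qquad\Gamma_{D_n}(M(u),M(v))=\sigma h(u,v)^2 .
\end{equation}
In the same way, $D_nU=\frac{\sigma-1}{2}U''-UU'$ and
\[
\Gamma_{D_n}(U(u),U(v))=\sigma\sum_i\phi_i(u)^2\phi_i(v)^2,\quad
\Gamma_{D_n}(U(u),M(v))=\sigma\sum_iz_i\phi_i(u)^2\phi_i(v)^2 .
\]
All Laurent coefficients at infinity of these expressions lie in $\cA_n$. The
first claim follows from \eqref{eq:chain}.

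For the second it is enough to show that $Y_n$ commutes with $W_{ij}$. In the
variables $s=z_i+z_j$ and $t=z_i/s$ we have
$W_{ij}=\sigma t(1-t)\partial_t^2+(1-2t)\partial_t$. The two terms of $Y_n$ that
involve $z_i$ and $z_j$ add up to
$\sigma s\partial_s^2+2\partial_s+s^{-1}W_{ij}$, which commutes with $W_{ij}$.
\end{proof}

Give the points degree one and the weights degree two. Both $D_n$ and $Y_n$ lower
the degree by two, so their exponentials on $\cA_n$ are finite sums.

Stripping is inverted by the \emph{bordering} map
\[
\mathsf B_b:\rr\times\cS_{n-1}\to\cS_n,\qquad
\mathsf B_b(c,(P,Q))=\big((u-c)P-Q,\;b^2P\big).
\]

\begin{lem}\label{lem:border}
Let $\mathcal L=\frac\sigma2\partial_c^2+Y_{n-1}+D_{n-1}$. For $f\in\cA_n$ and
$b>0$,
\[
(D_nf)\circ\mathsf B_b=\mathcal L(f\circ\mathsf B_b).
\]
\end{lem}

\begin{proof}
The operator $D_n$ commutes with rescaling the weights, so we may take $b=1$.
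Both sides are polynomials. We may therefore work where $(P,Q)$ has distinct
points and positive weights, in which case so does its image. Mark the quantities
attached to the image by a tilde. Then
\[
\tilde M=\frac{1}{u-c-M},\qquad\tilde U=U+(1-M')\tilde M,\qquad
\tilde h(u,v)=\tilde M(u)\tilde M(v)(1+h(u,v)).
\]
We have $Y_{n-1}M=U$ and $\Gamma_{Y_{n-1}}(M(u),M(v))=2\sigma h$. Together with
\eqref{eq:chain} and \eqref{eq:DM}, this gives
\begin{align*}
\Gamma_{\mathcal L}(\tilde M(u),\tilde M(v))
&=\tilde M(u)^2\tilde M(v)^2(\sigma+2\sigma h+\sigma h^2)=\sigma\tilde h^2,\\
\mathcal L\tilde M
&=\tilde M^2\Big(U(1-M')+\frac{\sigma-1}{2}M''\Big)+\sigma\tilde M^3(1-M')^2
=\frac{\sigma-1}{2}\tilde M''-\tilde U\tilde M' .
\end{align*}
The last equality uses $\tilde M'=-\tilde M^2(1-M')$ and
$\tilde M''=2\tilde M^3(1-M')^2+\tilde M^2M''$.

These are the formulas \eqref{eq:DM} in size $n$. So the two operators agree on
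the moments $\tilde\mu_k$, and so do their forms $\Gamma$. Near a marked spectrum
with distinct points and positive weights, $\tilde\mu_0,\dots,\tilde\mu_{2n-1}$
are local coordinates, because their Jacobian is $\prod\tilde z_i$ times a
confluent Vandermonde determinant. The lemma now follows from \eqref{eq:chain}.
\end{proof}

The algorithm of Section \ref{sec:def} can be started from any $X\in\cS_n$. Let
$J$ be the matrix it produces, and let $J^{(k)}$ be the block of $J$ with indices
$k,\dots,n$. Define
\[
\widehat X=\big(\det(u-J),\;b_1^2\det(u-J^{(2)})\big)\in\cS_n .
\]
By the interpretation of stripping, the $c_k$ and the weights before each heating
are bounded in terms of $|X|$. So $|\widehat X|$ has exponential moments.

\begin{prop}\label{prop:factor}
For $f\in\cA_n$ and $X\in\cS_n$ we have $\ee f(\widehat X)=(\e^{Y_n+D_n}f)(X)$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Write the result of
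heating $X$ as $\mathsf B_{b_1}(c_1,X^-)$. By Lemmas \ref{lem:commute} and
\ref{lem:border} and the induction hypothesis,
\begin{align*}
(\e^{Y_n+D_n}f)(X)&=(\e^{Y_n}\e^{D_n}f)(X)
=\ee\big[(\e^{D_n}f)(\mathsf B_{b_1}(c_1,X^-))\big]\\
&=\ee\Big[\big(\e^{\frac\sigma2\partial_c^2}\e^{Y_{n-1}+D_{n-1}}
(f\circ\mathsf B_{b_1})\big)(c_1,X^-)\Big]
=\ee f\big(\mathsf B_{b_1}(c_1+g_1,\widehat{X^-})\big).
\end{align*}
Expanding $\det(u-J)$ along its first row shows that the last argument of $f$ is
$\widehat X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
For $f\in\cA_n$ let $(\Pi f)(P)=(\e^{Y_n}f)(P,0)$. This is the average of $f$
over i.i.d.\ $\cG(0)$ weights, and it is a symmetric polynomial in the points.
The operator $D_n$ preserves the degree in the weights, so
\begin{equation}\label{eq:zero}
(\e^{Y_n+D_n}f)(P,0)=(\e^{D_n}\Pi f)(P).
\end{equation}
Let $P_a=\prod(u-a_i)$. We claim that for symmetric polynomials $\varphi$ in the
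points,
\begin{equation}\label{eq:nu}
(\e^{D_n}\varphi)(P_a)=\int\varphi\,\d\nu_a .
\end{equation}
Put $a'=(a_1,\dots,a_{n-1})$. The first component of
$\mathsf B_1(a_n,(P_{a'},0))$ is $P_a$, and $\e^{D_n}\varphi$ does not depend on
the weights. Let $f_g(P,Q)=\varphi((u-a_n-g)P-Q)$. By Lemma \ref{lem:border},
\eqref{eq:zero} and induction on $n$,
\[
(\e^{D_n}\varphi)(P_a)=\ee\big[(\e^{Y_{n-1}+D_{n-1}}f_g)(P_{a'},0)\big]
=\ee\int\Pi f_g\,\d\nu_{a'} .
\]
The right side is $\int\varphi\,\d\nu_a$ by the definition \eqref{eq:secular}.
This proves \eqref{eq:nu}.

Now take $X=(P_a,0)$. Proposition \ref{prop:factor}, \eqref{eq:zero} and
\eqref{eq:nu} give $\ee f(\widehat X)=\int\Pi f\,\d\nu_a$ for all $f\in\cA_n$.
These are the moments of a sample from $\nu_a$ with independent $\cG(0)$ weights.
Such a sample has exponential moments, since the step \eqref{eq:secular}
increases $\max|\lambda_j|$ by at most $|a_n+g|+(\sum z_j)^{1/2}$. We conclude by
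Lemma \ref{lem:moments} and Cramer's rule.
\end{proof}

\subsection{Approximation}\label{sec:approx}

From now on $a$ is given by \eqref{eq:crit} and $\eps=N^{-1/3}$. We claim that
before step $k\le N$, the marked spectrum consists of $N-k+1$ points at zero with
zero weight, together with $K$ points
\[
\sqrt N(1-\eps w_i)\quad\text{with weights}\quad q_i/\eps .
\]
Let $X_k=(P,Q)\in\cS_K$ encode $(w,q)$, in the variable $\zeta$ defined by
$u=\sqrt N(1-\eps\zeta)$. The claim holds for $k=1$, with $w_i=-\alpha_i$ and
$q_i=0$.

Suppose it holds at step $k$. Heating replaces $q_i$ by $\tilde q_i$, where
$\tilde q_i/\eps\sim\cG(q_i/\eps)$. Independently, it gives the points at zero a
total weight $N\kappa$, which is a sum of $N-k+1$ independent $\cG(0)$ variables.
Define $\tilde Q,\tilde S,\tilde R$ using the weights $\tilde q_i$, and put
\[
\rho=\kappa+\eps^2\tilde S,\qquad\hat Q=\tilde Q-\eps\tilde R,\qquad
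\hat S=\sum_i(1-\eps w_i)\tilde q_i .
\]

\begin{lem}\label{lem:step}
The claim holds after step $k$. We have $b_k^2=N\rho$ and
$c_k=\sqrt N\eps^2\hat S/\rho$, and $X_{k+1}=(P^+,Q^+)$ is given by
\begin{equation}\label{eq:step}
P^+=P-\frac{\eps}{\rho}\hat Q,\qquad
Q^+=\frac{(1-\eps\zeta)\hat Q+\eps\hat SP^+}{\rho}.
\end{equation}
\end{lem}

\begin{proof}
The total weight after heating is $N\kappa+\tilde S/\eps=N\rho$. The function
$\sum z_i/(u-\lambda_i)$ of the heated spectrum is
\[
M=\sqrt N\Big(\frac{\kappa}{1-\eps\zeta}-\eps\frac{\tilde Q}{P}\Big)
=\frac{\sqrt N\rho\,P^+}{(1-\eps\zeta)P}.
\]
So the new points are $N-k$ points at zero and the $K$ roots of $P^+$.
Furthermore,
\[
\frac{b_k^2}{M}=\sqrt N(1-\eps\zeta)\frac{P}{P^+}
=u-\frac{\sqrt N\eps^2\hat S}{\rho}+\sqrt N\eps\frac{Q^+}{P^+},
\]
and $\deg Q^+<K$. Comparing this with \eqref{eq:strip} proves the lemma.
\end{proof}

Define $r_k$, $s_k$ and $\Omega_k$ by
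\begin{equation}\label{eq:rs}
b_k^2=N(1+\eps r_k),\qquad c_k+g_k=\sqrt N\eps s_k,\qquad
\Omega_k=-\sum_{j<k}(r_j+s_j).
\end{equation}
Let $X^N(x)=X_{1+\lfloor x/\eps\rfloor}$ and
$\Omega^N(x)=\Omega_{1+\lfloor x/\eps\rfloor}$.

\begin{prop}\label{prop:diffusion}
The system \eqref{eq:mp} has a solution $X$, and $(X^N,\Omega^N)$ converges in
law to $(X,\Omega)$, locally uniformly. For each $\ell>0$ we have
$\max_{k\le\ell/\eps}|s_k|\to0$ in probability.
\end{prop}

\begin{proof}
Fix $\ell$ and $C$. The set $\{\Lambda\le C\}\subset\cS_K$ is compact. Write
$\cO(\delta)$ for a quantity whose $L^p$ norm given the past is $O(\delta)$ for
every fixed $p$, uniformly over $k\le\ell/\eps$ and $\Lambda(X_k)\le C$. For
polynomials this is meant coefficientwise.

By \eqref{eq:laplace}, the increments $\tilde q_i-q_i$ are conditionally
independent, with mean $\eps$ and variance $2\sigma\eps q_i+\sigma\eps^2$. Their
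cumulants of order $j\ge2$ are $O(\eps^{j-1})$, so they are $\cO(\eps^{1/2})$.
The variable $\kappa$ has mean $1-(k-1)\eps^3$ and variance
$\sigma\eps^3(1+o(1))$. It is Gamma distributed, so $\kappa-1=\cO(\eps^{3/2})$
and $1/\kappa=\cO(1)$. Since $\rho\ge\kappa$, we get $1/\rho=1+\cO(\eps^{3/2})$.
Lemma \ref{lem:step} now gives
\begin{gather*}
P^+-P=-\eps Q+\cO(\eps^{3/2}),\qquad
Q^+-Q=\sum_i(\tilde q_i-q_i)P_i-2\eps R+\cO(\eps^{3/2}),\\
r_k=\frac{\kappa-1}{\eps}+\eps S+\cO(\eps^{3/2}),\qquad
s_k=\eps^{1/2}g_k+\eps S+\cO(\eps^{3/2}).
\end{gather*}
Put $\xi_k=-(\kappa-\ee\kappa)/\eps-\eps^{1/2}g_k$. This variable is centered,
has variance $2\sigma\eps(1+o(1))$, and is independent of the past and of the
$\tilde q_i$. We have
\begin{equation}\label{eq:dOmega}
\Omega_{k+1}-\Omega_k=(k-1)\eps^2+\xi_k-2\eps S+\cO(\eps^{3/2}).
\end{equation}

Consider the chain $(X_k,\sum_{j<k}\xi_j)$. By the above and \eqref{eq:bez}, the
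conditional means and covariances of its increments are, up to $o(\eps)$, equal
to $\eps$ times the drift and covariance of \eqref{eq:mp} together with an
uncorrelated Brownian motion of variance $2\sigma=4/\beta$. The fourth moments of
the increments are $O(\eps^2)$. In particular, by \eqref{eq:Lambda}, the
conditional mean increment of $\Lambda(X_k)$ is $K\eps+o(\eps)$. Optional
stopping gives
\[
\limsup_{N\to\infty}\pp\Big[\max_{k\le\ell/\eps}\Lambda(X_k)>C\Big]
\le\frac{\sum_i\alpha_i^2+K\ell}{C}.
\]
So the chain stays in a compact set with probability close to one. The standard
diffusion approximation \cite[Section 11.2]{SV} shows that it is tight. It also
shows that every limit point has the form $(X,\frac{2}{\sqrt\beta}B)$, where in
the joint filtration $X$ solves \eqref{eq:mp}, $B$ is a Brownian motion, and
$\langle B,\cN\rangle=0$.

We check that $B$ is independent of $X$. For a compactly supported step function
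$\varphi$, put $\mathcal E_\varphi=\exp(\int\varphi\,\d B-\frac12\int\varphi^2)$.
Under $\mathcal E_\varphi\,\pp$ the process $X$ still solves \eqref{eq:mp}. By
Lemma \ref{lem:unique}, $\ee[\Psi(X)\mathcal E_\varphi]=\ee\Psi(X)$ for all
bounded measurable $\Psi$. The $\mathcal E_\varphi$ span a dense subspace of the
square integrable functionals of $B$, which proves independence. The limit point
is therefore unique. Summing \eqref{eq:dOmega} gives the convergence of
$\Omega^N$ to \eqref{eq:Omega}. The last claim follows from
$s_k=\cO(\eps^{1/2})$ and a union bound with fourth moments.
\end{proof}

This completes the proof of Proposition \ref{prop:wd}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $(\lambda_j,z_j)$ be as in Theorem \ref{thm:matrix}, and put
$x_j=N^{1/6}(2\sqrt N-\lambda_j)$. For $\Im E>0$ set $u=2\sqrt N-N^{-1/6}E$, and
define $m_k(E)$ by
\[
b_k^2\,(u-J^{(k)})^{-1}_{11}=\sqrt N(1+\eps m_k).
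\]
Then $\Im m_k>0$. The Schur complement formula and \eqref{eq:rs} give
\begin{equation}\label{eq:rec}
m_k=\frac{m_{k+1}+r_k+s_k+\eps E}{1-\eps(m_{k+1}+s_k+\eps E)}.
\end{equation}
The first of these functions is
\begin{equation}\label{eq:mN}
m^N(E):=m_1(E)=\sum_{j=1}^{N+K}\frac{z_j}{x_j-E}-N^{1/3}.
\end{equation}
Let $y_1<y_2<\cdots$ be the solutions of
\begin{equation}\label{eq:y}
m^N(y)+\eps y+\eps^{1/2}g=0 .
\end{equation}
This is the step \eqref{eq:secular} with a further spike $\alpha_{K+1}=0$,
written in edge coordinates. By Theorems \ref{thm:matrix} and \ref{thm:LS},
$(x_j,y_j)_j$ converges in law to $(\mfa^{(K)}_j,\mfa^{(K+1)}_j)_j$ for that
value of $\alpha_{K+1}$.

Pass to a subsequence and use Skorokhod's representation. We may then assume that
almost surely $x_j\to\mfa_j$ and $y_j\to\mfb_j$, that $g$ converges, that the
weights converge to an i.i.d.\ $\cG(0)$ sequence $(z^\infty_j)$, and that the
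limits in Proposition \ref{prop:diffusion} hold. By Lemma \ref{lem:lp} and the
deterministic Lemma \ref{lem:det},
\[
m^N(E)\to m(E)\qquad\text{for all }\Im E>0,
\]
where $m$ is the Weyl function of $\cH$.

We next extend this convergence across the real line. The sums
$\sum_jz_j/(1+x_j^2)=\Im m^N(\mathrm i)$ are bounded, and
\[
m^N(E)-m^N(\mathrm i)=(E-\mathrm i)\sum_j\frac{z_j}{(x_j-E)(x_j-\mathrm i)}.
\]
So for each $r$, the functions $m^N(E)-\sum_{j\le r}z_j/(x_j-E)$ are eventually
bounded on each compact subset of $\cc\setminus[\mfa_{r+1},\infty)$. They
converge there by Vitali's theorem. Since $\mfa_r\to\infty$, the function $m$ is
meromorphic, with simple poles at the $\mfa_j$ and residues $-z_j^\infty$. Also
$m^N\to m$ locally uniformly away from these poles. The $\mfb_j$ strictly
interlace the $\mfa_j$, so \eqref{eq:y} gives $m(\mfb_j)=0$. There are no other
zeros, because $m$ is strictly increasing on each real interval free of poles and
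is nonreal off the real line.

Consider meromorphic functions that are real on $\rr$, map the upper half-plane
to itself, and have the given zeros and poles. The ratio of two such functions is
entire and zero free. It is positive on $\rr$, and its argument lies in
$(-\pi,\pi)$. Its logarithm thus has bounded imaginary part, so the ratio is a
positive constant. For $m$ this constant is fixed by the law of large numbers
$r^{-1}\sum_{j\le r}z_j^\infty\to1$. Hence $m$ is a fixed measurable function of
$(\mfa,\mfb)$.

Now consider $-F(\,\cdot\,;\mfa^{(K)},\bz^{(K+1)})$. Subtracting its values at two
real points shows that $\sum_jz^{(K+1)}_j/(1+(\mfa^{(K)}_j)^2)<\infty$. So it
extends to a meromorphic function of the same kind. Its poles are $\mfa^{(K)}$,
its zeros are $\mfa^{(K+1)}$, and its residues obey the same law of large
numbers. It is therefore the same measurable function of
$(\mfa^{(K)},\mfa^{(K+1)})$. This pair has the law of $(\mfa,\mfb)$, so $m$ and
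$-F$ have the same law. The statement about spectra, for all values of
$\alpha_{K+1}$ at once, follows from Proposition \ref{prop:weyl}(ii). \qed

\begin{proof}[Proof of Corollary \ref{cor:sing}]
The process $t\mapsto\e^{-t/2}B(\e^t)$ is stationary, ergodic and centered. By
this and Lemma \ref{lem:growth}, almost surely
\[
\lim_{\ell\to\infty}\frac{1}{\log\ell}\int_1^\ell
\Big(\Omega(x)-\frac{x^2}{2}\Big)\frac{\d x}{x^{3/2}}=-2K .
\]
So the laws of $\Omega$ for $K$ and $K'$ spikes are mutually singular. The map
$\Omega\mapsto m$ is measurable, and it is injective by Proposition
\ref{prop:weyl}(iii). The two laws of $m$ are therefore mutually singular. By
Theorem \ref{thm:main}, so are the laws of $(\mfa^{(K)},\bz^{(K+1)})$ and
$(\mfa^{(K')},\bz^{(K'+1)})$. These are product measures with the same second
factor, so their first factors are mutually singular.
\end{proof}

\appendix

\section{Spherical integrals and Wishart ensembles}\label{app:wishart}

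Put $\theta=\beta/2$, and let $I(a,\lambda)={}_0F_0^{(2/\beta)}(a,\lambda)$ be
the multivariate Bessel function. For classical $\beta$ it is the average of
$\exp\tr(AV\operatorname{diag}(\lambda)V^*)$ over Haar distributed $V$. For all
$\beta>0$ it is known \cite{For,PX} that
\begin{equation}\label{eq:density}
\frac{\d\nu_a}{\d\nu_0}(\lambda)=\e^{-\theta\|a\|_2^2/2}\,I(\theta a,\lambda).
\end{equation}

Start with points $a^{(1)}=a$ and weights $y^{(1)}=0$. At step $k$, replace the
weights by a probability vector $\pi^{(k)}$ and strip. Call the resulting number
$c_k$, the new points $a^{(k+1)}$ and the new weights $y^{(k+1)}$. We share
weight equally among equal points.

\begin{prop}\label{prop:bessel}
Let the $\pi^{(k)}$ be independent Dirichlet$(\theta,\dots,\theta)$ vectors. For
every $n\times n$ Jacobi matrix $J$ with spectrum $\lambda$,
\[
I(a,\lambda)=\ee\Big[\prod_{k=1}^n\e^{c_kJ_{kk}}\prod_{k=2}^n\prod_i
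{}_0F_1\big(\theta;\,y_i^{(k)}\pi_i^{(k)}J_{k-1,k}^2\big)\Big].
\]
\end{prop}

\begin{proof}
The density of $\cG(y)$ with respect to $\cG(0)$ is
$\e^{-\theta y}{}_0F_1(\theta;\theta^2yz)$. Consider the joint law of the heated
weights $z^{(k)}$ and the diagonal entries in the construction of $J_a$. Its
density with respect to the case $a=0$ is
\[
\prod_k\e^{\theta c_kJ_{kk}-\theta c_k^2/2}
\prod_i\e^{-\theta y^{(k)}_i}{}_0F_1\big(\theta;\theta^2y_i^{(k)}z_i^{(k)}\big).
\]
A change of basis preserves the Hilbert--Schmidt norm, so
$\sum_kc_k^2+2\sum_{k,i}y^{(k)}_i=\|a\|_2^2$. When $a=0$, the vectors
$\pi^{(k)}=z^{(k)}/b_k^2$ are independent Dirichlet vectors, independent of $J$.
Averaging over them gives the density of $J_a$ with respect to $J_0$. A Jacobi
matrix is determined by its spectral measure, so by Theorem \ref{thm:matrix} this
density equals \eqref{eq:density}. Both expressions are continuous in $J$. It
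remains to replace $\theta a$ by $a$.
\end{proof}

The $\beta$-Wishart ensemble with $p>n-1$ degrees of freedom and covariance
eigenvalues $1/a_i>0$ has density on $(0,\infty)^n$ proportional to \cite{DEKV}
\begin{equation}\label{eq:wishart}
I(-\theta a,\lambda)\prod_{i<j}|\lambda_i-\lambda_j|^\beta
\prod_j\lambda_j^{\theta(p-n+1)-1}.
\end{equation}
Run the above procedure with $\pi^{(k)}=z^{(k)}/\eta_k$ and
$\eta_k=\sum_iz_i^{(k)}$, where the $z^{(k)}$ are chosen as follows. Let
$z^{(1)}$ be i.i.d.\ $\cG(0)$. Put $\delta_k=\prod_ia_i^{(k)}$ and
$\delta_{n+1}=1$. After step $k$, sample
\[
\xi_k\sim\frac{\delta_{k+1}}{\beta\delta_k}\chi^2_{\beta(p-k+1)},
\qquad\text{and then}\qquad
a_i^{(k+1)}z_i^{(k+1)}\sim\cG\big(\xi_ky_i^{(k+1)}/a_i^{(k+1)}\big)
\]
independently over $i$.

\begin{cor}
Let $V$ be lower bidiagonal with $V_{kk}=\sqrt{\xi_k}$ and
$V_{k,k-1}=\sqrt{\eta_k}$. The eigenvalues of $J=VV^T$ have the density
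\eqref{eq:wishart}.
\end{cor}

\begin{proof}
We use three identities, the first of which is \eqref{eq:strip} at $u=0$:
\[
\frac{\delta_k}{\delta_{k+1}}+\sum_i\frac{y_i^{(k+1)}}{a_i^{(k+1)}}=c_k,\qquad
\sum_ia_i^{(k)}z_i^{(k)}=c_k\eta_k,\qquad
\prod_{k=1}^n\Big(\frac{\delta_k}{\delta_{k+1}}\Big)^{p-k+1}
\prod_{k=2}^n\delta_k=\delta_1^p .
\]
Also $J_{11}=\xi_1$, and for $k\ge2$ we have $J_{kk}=\xi_k+\eta_k$ and
$J_{k-1,k}^2=\xi_{k-1}\eta_k$. Multiply the conditional densities and integrate
out the $\pi^{(k)}$, using Proposition \ref{prop:bessel} with $-\theta a$ in
place of $a$. The density of $(\xi_1,\dots,\xi_n,\eta_2,\dots,\eta_n)$ is then
proportional to
\[
I(-\theta a,\lambda(J))\prod_{k=1}^n\xi_k^{\theta(p-k+1)-1}
\prod_{k=2}^n\eta_k^{\theta(n-k+1)-1}.
\]
With $\e^{-\theta\tr J}$ in place of the first factor, this is the Laguerre model
of \cite{DE}. The eigenvalue density of that model is \eqref{eq:wishart} with the
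same replacement. Both factors are functions of the spectrum, so the claim
follows.
\end{proof}

\section{Deterministic lemma}

\begin{lem}\label{lem:det}
Let $\Omega$ be continuous and in the limit point case, with Weyl function $m$,
and fix $\Im E>0$. For each $N$ let $r_k,s_k$ be real, let $\Omega_k$ be as in
\eqref{eq:rs}, and let the $m_k$ satisfy \eqref{eq:rec} with $\Im m_k\ge0$.
Suppose that $\Omega^N\to\Omega$ locally uniformly, and that
$\max_{k\le\ell/\eps}|s_k|\to0$ for each $\ell$. Then $m_1\to m(E)$.
\end{lem}

\begin{proof}
Put $\Theta_k=\Omega_{k+1}+s_k+\eps E$. By \eqref{eq:rec}, the matrix
\[
A_k=\begin{pmatrix}1+\eps\Omega_k&\eps(E+\Omega_k\Theta_k)\\
-\eps&1-\eps\Theta_k\end{pmatrix}
\]
sends $(m_{k+1}-\Omega_{k+1},1)^T$ to a nonzero multiple of
$(m_k-\Omega_k,1)^T$. Let $v_1$ be the unit vector in the direction of
$(m_1,1)^T$, and let $v_{k+1}=A_k^{-1}v_k$. Uniformly in $k\le\ell/\eps$,
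\[
A_k^{-1}=I+\eps\begin{pmatrix}-\Omega(k\eps)&-E-\Omega(k\eps)^2\\
1&\Omega(k\eps)\end{pmatrix}+o(\eps).
\]
This is an Euler scheme for \eqref{eq:ode}. Along any subsequence on which $v_1$
converges, Gronwall's inequality shows that $v_{1+\lfloor x/\eps\rfloor}$
converges locally uniformly to a nonzero solution $(\psi^{[1]},\psi)^T$. Since
$\Im m_k\ge0$, we have $\Im(\psi^{[1]}\bar\psi)\ge0$ everywhere. By
\eqref{eq:ode}, the derivative of this function is $-\Im E\,|\psi|^2$. Hence
$\psi\in L^2$. By Proposition \ref{prop:weyl}(i), the limit of $v_1$ is a
multiple of $(m(E),1)^T$. This holds along every such subsequence, so
$m_1\to m(E)$.
\end{proof}

\end{document}
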